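# Duflo–Serganova functors classify the tensor ideals of algebraic supergroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any affine algebraic supergroup in characteristic zero. We classify its thick and localizing tensor ideals and compute its Balmer spectrum, including the topology. The points of the spectrum are given by the Duflo–Serganova functors. We also show that, up to extension of scalars, these are the only homological tensor functors to super vector spaces, and we determine their full supergroups of symmetries.

## 1. Introduction

Let $k$ be algebraically closed of characteristic zero. Let $G$ be an affine algebraic supergroup over $k$, with underlying group $G_0$ and Lie superalgebra $\mathfrak g=\mathfrak g_0\oplus\mathfrak g_1$. Write $\operatorname{Rep}G$ for the category of rational modules and $\operatorname{rep}G$ for the finite-dimensional ones. One calls $G$ *quasireductive* if $G_0$ is reductive.

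An odd element $x$ is *homological* if $x^2=\frac12[x,x]$ is semisimple. The Duflo–Serganova functor $DS_x$ then sends a module to the cohomology of $x$ on the kernel of $x^2$ [DS, GHSS]. We ask how much of the representation theory these functors detect, whether there are other functors like them, and what their symmetries are.

### Previous results

For finite groups and finite group schemes, tensor ideals are classified by cohomological support [BCR, FP, BIKP]. For supergroups the cohomology ring is too small to do this, and the following was known.

* Boe, Kujawa and Nakano [BKN] classified the thick tensor ideals for $\mathfrak{gl}(m|n)$ and for detecting subalgebras.
* Hamil and Nakano [HN] classified the localizing tensor ideals for detecting subalgebras and computed Balmer spectra in type A. Their general result assumes a suitable splitting subgroup and a realization hypothesis.
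* Duflo–Serganova functors detect projectivity of finite-dimensional modules in the Kac–Moody case [DS, GHSS, SV]. A Chouinard-type criterion for quasireductive supergroups, due to Pevtsova, Serganova and Sherman, is announced in [SSV].
* For finite $G_0$ the spectrum is known. In this case Sherman [S2] showed that all semi-exact tensor functors to super vector spaces are Duflo–Serganova functors. He names quasireductive supergroups as the natural next case.
* Sherman [S1] introduced the symmetry group $\underline{\operatorname{Aut}}^\otimes(DS_x)$ and a supergroup $\widetilde{G_x}=\operatorname{Spec}DS_{\operatorname{ad}x}k[G]$ mapping to it. All symmetries are determined there only in examples for $GL(1|1)$ and $\mathbb G_a^{0|1}$.

I know of no previous classification of thick tensor ideals for the families $OSp(m|2n)$, $Q(n)$ or $P(n)$.

### New results

Fix a maximal torus $T\subset G_0$ with Lie algebra $\mathfrak t$, and consider the ordinary affine cone
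$$V=\{x\in\mathfrak g_1: x^2\in\mathfrak t\}.$$
Every homological element is conjugate into $V$. By a *point* we mean an element $x\in V(K)$, for a field extension $K/k$. Let $\Gamma(x)$ be the smallest closed $G_0$-stable cone in $\mathfrak g_1$ that is defined over $k$ and contains $x$. Write $x\sim y$ if $\Gamma(x)=\Gamma(y)$. Define
$$X_G=V/\!\sim ,$$
the quotient of the underlying space of the scheme $V$, **with the quotient topology**. Concretely, closed subsets of $X_G$ correspond to closed cones $Z\subset V$ with $G_0Z\cap V=Z$.

Let $\mathcal T$ be the homotopy category of complexes of injective $G$-modules. Its compact objects form $D^b(\operatorname{rep}G)$. The functors $DS_x$ extend to complexes (§2), and we put
$$\operatorname{supp}C=\{x\in X_G: DS_xC\ne0\}.$$

**Theorem A.** *Let $G$ be any affine algebraic supergroup over $k$.*

1. *The map $Z\mapsto\{C:\operatorname{supp}C\subset Z\}$ is a bijection from subsets of $X_G$ to localizing tensor ideals of $\mathcal T$. In particular, only the zero object has empty support.*
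2. *The supports of objects of $D^b(\operatorname{rep}G)$ are exactly the closed subsets of $X_G$. Thick tensor ideals correspond bijectively to specialization-closed subsets, and $x\mapsto\ker DS_x$ is a homeomorphism*
$$X_G\;\cong\;\operatorname{Spc}D^b(\operatorname{rep}G).$$
3. *Every smashing tensor ideal of $\mathcal T$ is generated by compact objects.*

By Deligne's theorem [D], every finitely generated symmetric tensor category $\mathcal C$ of moderate growth over $k$ satisfies $\mathcal C\oplus\Pi\mathcal C=\operatorname{rep}G$ for some $G$. So Theorem A covers all such categories.

**Corollary B.** *Let $G$ be quasireductive.*

1. *A module $M$ is projective if and only if $DS_xM=0$ for all points $x\neq0$. If $\dim M<\infty$, points over $k$ suffice.*
2. *The Balmer spectrum of the stable category of $\operatorname{rep}G$ is $X_G\setminus\{0\}$. The localizing tensor ideals of the stable category of $\operatorname{Rep}G$ correspond to the subsets of $X_G\setminus\{0\}$.*

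Let $T_x\subset T$ be the smallest subtorus whose Lie algebra contains $x^2$. Let $\ell$ and $r$ denote the left and right regular actions on $k[G]$.

**Theorem C.** *Let $G$ be any affine algebraic supergroup over $k$.*

1. *Every homological tensor functor $D^b(\operatorname{rep}G)\to\mathrm{sVec}_L$ becomes isomorphic to some $DS_x$ after extending the field $L$.*
2. *For $x\in V(k)$, the functor $DS_x$ on $D^b(\operatorname{rep}G)$ has*
$$\underline{\operatorname{Aut}}^\otimes(DS_x)=\operatorname{Spec}H\big(k[G]^{T_x\times T_x}[t^{\pm1}],\ \ell(x)+t\,r(x)\big).$$
3. *If a cocharacter $\gamma$ of $G_0$ satisfies $\operatorname{Ad}\gamma(t)x=tx$, this group is $\widetilde{G_x}\rtimes\mathbb G_m$.*

*If $G$ is quasireductive, then (1) applies to every middle-exact tensor functor on $\operatorname{rep}G$ that kills projectives. For $x\ne0$, (2) and (3) then also compute the automorphisms of $DS_x$ on $\operatorname{rep}G$.*

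For example, let $x\in\mathfrak{gl}(m|n)_1$ have square zero and rank $d>0$. By (3) and [S1, Theorem 1.2], the full symmetry group of $DS_x$ is
$$\big(GL(m-d|n-d)\times\mathbb G_a^{0|d}\big)\rtimes\mathbb G_m .$$

The topology in Theorem A is in general finer than the one induced from $\mathfrak g_1$. For $Q(2)$ we have $\mathfrak g_1=\mathfrak{gl}_2$, and $V$ is the union of the diagonal and the traceless matrices. The diagonal matrices of rank at most one define a closed subset of $X_G$. It omits the nilpotent matrix $E_{12}$, although $E_{12}$ is a limit of their conjugates.

### Method

The main step (§4) builds the trivial module from explicit complexes attached to subvarieties of $V$. We do this by filtering the de Rham complex of $G/T$. The step is inspired by Quillen's use of flag varieties [Q] and by Carlson's generation theorem for finite groups [C]. The use of residue objects follows Neeman [N1]. The topology is determined in §6 by an orthogonality argument. No classification of supergroups is used.

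## 2. Preliminaries

### Complexes

A complex is a $\mathbb Z$-graded $G$-module with an *odd* differential $\partial$ of degree one that supercommutes with the action. Signs are governed by parity alone, and morphisms are even. Replacing $C^i$ by $\Pi^iC^i$ recovers the usual convention, compatibly with tensor products. Degree and parity shifts are tensor products with invertible objects, so they preserve all ideals.

Put $R=k[G]$, regarded as a $G$-module through $\ell$. Invariants $R^H$ refer to $r$. We use two standard facts (see [M]).

* Under $r$, the $\mathfrak g$-module $R$ is coinduced from the $\mathfrak g_0$-module $k[G_0]$.
* As a superalgebra with right $G_0$-action, $R\cong R^{G_0}\otimes k[G_0]$, where $R^{G_0}\cong\Lambda\mathfrak g_1^*$.

For a module $M$, view $M\otimes R$ as the $M$-valued functions on $G$. The *tensor identity* is the automorphism
$$f\longmapsto\big(g\mapsto g^{-1}f(g)\big).\tag{2.1}$$
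It carries the diagonal action through $M$ and $\ell$ to $1\otimes\ell$. It carries $1\otimes r$ to the diagonal action through $M$ and $r$. In particular, a tensor product with an injective module is injective.

### The category $\mathcal T$

By [K2, §2], $\mathcal T$ is compactly generated, and injective resolution $M\mapsto iM$ identifies $D^b(\operatorname{rep}G)$ with the subcategory $\mathcal T^c$ of compact objects. Moreover, for $C\in\mathcal T$, maps $ik\to C$ are the same as homotopy classes of maps $k\to C$. Short exact sequences of complexes of injectives are termwise split, so they give triangles.

Let $A$ be a bounded below acyclic complex and $C\in\mathcal T$. The truncations $\tau_{\le n}A$ give an exhaustive, termwise split filtration of $A\otimes C$ with contractible quotients. Hence $A\otimes C$ is contractible. It follows that $\mathcal T$ is tensor triangulated with unit $\mathbf 1=ik$, and that its compact objects are dualizable.

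Write $\langle\cdots\rangle$ for the localizing tensor ideal generated by a class of objects. We use the following general results.

**(F1)** [N2, Theorem 2.1; BF, Theorem 4.1]. Let $\mathcal I\subset\mathcal T^c$ be a thick tensor ideal. Then $\langle\mathcal I\rangle\cap\mathcal T^c=\mathcal I$. There is a triangle $e_{\mathcal I}\to\mathbf 1\to f_{\mathcal I}$ with $e_{\mathcal I}\in\langle\mathcal I\rangle$ and $f_{\mathcal I}\otimes\mathcal I=0$. The functor $-\otimes f_{\mathcal I}:\mathcal T^c/\mathcal I\to\mathcal T$ is fully faithful.

Consequently, if $M$ is compact and $B$ is a summand of $M\otimes f_{\mathcal I}$, then $B\oplus\Sigma B\cong N\otimes f_{\mathcal I}$ for some compact $N$. Indeed, $B\oplus\Sigma B$ is the cone of the complementary idempotent.

**(F2)** [K1, §2]. A homological functor $\Phi$ from $\mathcal T^c$ to super vector spaces extends to a coproduct-preserving homological functor on $\mathcal T$. The extension is $\Phi(C)=\operatorname{colim}_{M\to C}\Phi(M)$, with $M$ compact.

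### Duflo–Serganova functors on complexes

Let $x\in V(K)$. The torus $T_x$ is defined over $k$, and a character $\mu$ of $T$ is trivial on $T_x$ exactly when $\mu(x^2)=0$. Since $[x^2,x]=0$, the torus $T_x$ fixes $x$. For a complex $C$ put
$$C_K=\bigoplus_iC^i\otimes K,\qquad D_x=\partial+x,\qquad DS_xC=H(C_K^{T_x},D_x).$$
Thus $DS_0$ is total cohomology.

On a nontrivial weight space of $T_x$, the operator $D_x^2=x^2$ is a nonzero scalar $c$, so $[D_x,D_x/2c]=1$ there. Splitting the trivial weight space by linear algebra, we obtain a decomposition
$$C_K\cong DS_xC\oplus C'.\tag{2.2}$$
It is compatible with $T_x$ and $D_x$, the operator $D_x$ vanishes on the first summand, and $C'$ carries an odd $T_x$-equivariant operator $h$ with $[D_x,h]=1$. This gives the Künneth formula
$$DS_x(C_1\otimes C_2)=DS_xC_1\otimes_KDS_xC_2 .$$

The functor $DS_x$ is homotopy invariant, homological, and commutes with filtered colimits of complexes. It kills bounded below acyclic complexes, because the top degree of a cocycle can be lowered repeatedly by subtracting coboundaries. Hence $DS_x(iM)=DS_xM$, and $DS_x$ is a symmetric monoidal functor on $\mathcal T$.

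**Lemma 2.1.** *We have $x\sim y$ if and only if, over a common field extension, $y$ is conjugate under $G_0$ to $cx$ for a scalar $c\ne0$. In that case $DS_xC=0$ if and only if $DS_yC=0$. The space $X_G$ is noetherian and sober.*

*Proof.* The cone $\Gamma(x)$ is the closure of the image of the orbit map $(G_0\times\mathbb G_m)_K\to\mathfrak g_1$. So $G_0$ permutes its irreducible components transitively, and their generic points lie in that image. If $\Gamma(x)=\Gamma(y)$, the two images meet, which gives the conjugacy. The converse is clear.

Vanishing of $DS_xC$ is unaffected by field extension and by conjugation. It is unaffected by scaling, because the operator $c^{\deg}$ conjugates $\partial+cx$ to $c(\partial+x)$.

As a quotient of $V$, the space $X_G$ is noetherian, and each closed subset is a finite union of closures of points. The closed sets $\Gamma(x)\cap V$ show that it is $T_0$. Hence it is sober. ∎

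So support is well defined, and $\operatorname{supp}(C_1\otimes C_2)=\operatorname{supp}C_1\cap\operatorname{supp}C_2$. We use the same letter for a point and its class in $X_G$.

## 3. Residue objects

Let $S=k[\mathfrak g_1]$ be the ordinary, purely even polynomial ring, with linear forms in degree one. Let $\xi=\sum e_i\otimes s_i\in\mathfrak g_1\otimes S$ be the tautological element. For a graded $S$-module $N$, the operator
$$\delta=r(\xi)=\sum r(e_i)\otimes s_i$$
on $R\otimes N$ is odd of degree one and supercommutes with $G$. It satisfies $\delta^2=r(\xi^2)$.

For an irreducible closed subset $Y\subset V$ with generic point $\eta$, put $T_Y=T_\eta$. This torus fixes $Y$ pointwise, and it contains $T_y$ for every point $y$ of $Y$. If $Y$ is a cone and $N$ is a graded $k[Y]$-module, then
$$E_Y(N)=(R^{T_Y}\otimes N,\ \delta)$$
is therefore a complex of injective $G$-modules. The functor $E_Y$ is exact and preserves direct sums.

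For $x\in V(K)$, define the *residue object*
$$\kappa_x=\big(R^{T_x}\otimes K[t^{\pm1}],\ t\,r(x)\big),$$
where $t$ is even of degree one. It is a supercommutative differential graded algebra.

**Lemma 3.1.** *For $C\in\mathcal T$ we have*
$$C\otimes\kappa_x\cong DS_xC\otimes_K\kappa_x,\qquad \operatorname{Hom}(\mathbf 1,C\otimes\kappa_x)\cong(DS_xC)_{\bar0}.$$
*In the second isomorphism, an even cocycle $v=\sum v_i$, with $v_i\in C^i\otimes K$, corresponds to the invariant function $\phi_v(g)=\sum t^{-i}gv_i$.*

*Proof.* Apply (2.1), and then use powers of $t$ to move each $C^i$ to degree zero. This identifies $C\otimes\kappa_x$ with
$$\big((C_K\otimes R)^{T_x}[t^{\pm1}],\ \ t(D_x\otimes1+1\otimes r(x))\big),$$
where $G$ now acts only on $R$. In the decomposition (2.2), the summand coming from $C'$ is contracted by $t^{-1}h\otimes1$. The other summand is $DS_xC\otimes_K\kappa_x$. Taking $G$-invariants in the displayed complex gives the second assertion. ∎

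In particular $\kappa_x\neq0$.

**Lemma 3.2.** *Let $Y\subset V$ be an irreducible closed cone, $a\in k[Y]$ a homogeneous element, and $J\subset k[Y]$ a homogeneous ideal. Let $N$ be a graded $k[Y][a^{-1}]$-module in which every element is killed by a power of $J$. Then*
$$E_Y(N)\in\big\langle\kappa_x: x\text{ a point of }Y,\ J(x)=0,\ a(x)\ne0\big\rangle .$$

*Proof.* Put $A=k[Y][a^{-1}]$, and call a graded $A$-module *good* if it satisfies the conclusion. Good modules are closed under sums, summands and shifts. They have the two-out-of-three property in short exact sequences. By the telescope sequence, they are also closed under countable increasing unions.

Let $\mathfrak p\supset JA$ be a homogeneous prime of $A$. The subscript $(\mathfrak p)$ denotes inversion of the homogeneous elements outside $\mathfrak p$. If $\mathfrak p$ is not the vertex, the graded residue field $A_{(\mathfrak p)}/\mathfrak pA_{(\mathfrak p)}$ has the form $K[t^{\pm1}]$. There $\xi$ becomes $tx$, for a point $x\in Y(K)$ with $J(x)=0$ and $a(x)\neq0$. The functor $E_Y$ sends this module to $\kappa_x^{T_Y}$, which is a summand of $\kappa_x$. At the vertex we get $R^{T_Y}$, a summand of $\kappa_0$. So all graded modules over these graded fields are good.

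Now induct on the largest dimension $d$ of $A/\mathfrak p$ for $\mathfrak p$ in the support of $N$. The primes attaining $d$ are homogeneous. The kernel and cokernel of
$$N\longrightarrow\bigoplus_{\dim A/\mathfrak p=d}N_{(\mathfrak p)}$$
have smaller $d$ or are zero, so they are good. Each $N_{(\mathfrak p)}$ is the union of the submodules annihilated by $\mathfrak p^n$. The successive quotients are modules over the graded residue field. So each $N_{(\mathfrak p)}$ is good, and hence so is $N$. ∎

## 4. Generating the unit

**Theorem 4.1.** *There are finitely many irreducible closed cones $Y_j\subset V$ such that $\mathbf 1$ lies in the thick subcategory generated by the objects $M\otimes E_{Y_j}(k[Y_j])$ with $M$ compact.*

*Proof.* Put $P=S\otimes\Lambda(\mathfrak g_0/\mathfrak t)^*$, with the exterior generators odd and of degree one. Consider the relative Chevalley–Eilenberg complex for the action $r$:
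$$\Omega=C^\bullet(\mathfrak g,T;R)=(R\otimes P)^T .$$
This is the de Rham complex of $G/T$. Through $\ell$, it is a bounded below complex of injective $G$-modules.

*Step 1: $\Omega$ generates the unit.* Since $R$ is coinduced from $k[G_0]$, Shapiro's lemma gives
$$H^\bullet(\Omega)=H^\bullet(\mathfrak g_0,T;k[G_0])=H^\bullet_{\rm dR}(G_0/T).$$
The last equality holds because $G_0/T$ is affine. This variety is an affine-space bundle over the quotient of $G_0$ by a Borel subgroup, which is a finite disjoint union of flag varieties. Hence $H^\bullet(\Omega)$ is finite-dimensional, nonzero and purely even.

So $\Omega$ is compact, and its categorical dimension $\mathbf 1\to\Omega\otimes\Omega^\vee\to\mathbf 1$ is a positive integer. Thus $\mathbf 1$ is a summand of $\Omega\otimes\Omega^\vee$. It remains to build $\Omega$ from shifts of summands of complexes $E_Y(k[Y])$.

*Step 2: a finite filtration.* Write $P_p=S\otimes\Lambda^p(\mathfrak g_0/\mathfrak t)^*$. The differential of $\Omega$ is
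$$d=d_-+\delta+d_+ ,$$
where the three terms change $p$ by $-1$, $0$ and $1$. The term $d_+$ comes from the action of $\mathfrak g_0$ and from brackets with $\mathfrak g_0$. The term $\delta$ comes from the action of $\mathfrak g_1$. The term $d_-$ comes from the bracket $\mathfrak g_1\times\mathfrak g_1\to\mathfrak g_0$. Up to sign it is $1\otimes\iota$, where $\iota$ is contraction with $\xi^2$. Thus $(P,\iota)$ is the Koszul complex of the equations defining $V$.

Let $B_p\subset Z_p\subset P_p$ be the boundaries and cycles of $\iota$, and put $H_p=Z_p/B_p$. Define a finite decreasing filtration of $P$ by $T$-stable graded $S$-submodules:
$$F^{2p}=Z_p\oplus P_{>p},\qquad F^{2p+1}=B_p\oplus P_{>p}.$$
Each of $d_-,\delta,d_+$ preserves $(R\otimes F^j)^T$. So these are subcomplexes of $\Omega$, and their terms are injective.

The quotient belonging to $F^{2p+1}/F^{2p+2}$ is
$$\big(R\otimes(B_p\oplus P_{p+1}/Z_{p+1})\big)^T .$$
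Here $d_-$ maps the second summand isomorphically onto the first. Let $h$ be its inverse on the first summand and zero on the second. Then $[d,h]$ is the identity plus an operator that raises exterior degree. It is therefore invertible, and this quotient is contractible.

The quotient belonging to $F^{2p}/F^{2p+1}$ is $(R\otimes H_p)^T$, with differential $\delta$.

*Step 3: the remaining quotients.* The $S$-module $H_p$ is finitely generated and supported on $V$. It is graded by the free abelian group $\mathbb Z\times X^*(T)$. So it has a finite graded filtration whose quotients are, up to shifts, of the form $k[Y]\otimes k_\mu$. Here $Y\subset V$ is an irreducible closed $T$-stable cone and $\mu$ is a character of $T$. This filters $(R\otimes H_p)^T$ by subcomplexes, with quotients
$$E=(R\otimes k[Y]\otimes k_\mu)^T .$$

The torus $T_Y$ acts trivially on $k[Y]$, and $\xi^2|_Y$ takes values in its Lie algebra. So $\delta^2=r(\xi^2)$ acts on $E$ as multiplication by $-\mu(\xi^2)\in k[Y]$. But $\delta^2=0$ on $E$, and $k[Y]$ is a domain. Hence either $E=0$ or $\mu$ is trivial on $T_Y$. In the latter case $E$ is a $T$-weight space of $E_Y(k[Y])$, and so it is a direct summand. ∎

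Combining this with Lemma 3.2 for $a=1$ and $J=0$, we obtain
$$\mathbf 1\in\langle\kappa_x: x\text{ a point}\rangle.\tag{4.1}$$

## 5. Localizing ideals

We first separate inequivalent points by compact objects.

**Proposition 5.1.** *For every nonempty closed $G_0$-stable cone $\Gamma\subset\mathfrak g_1$, there is a compact object $C_\Gamma$ such that $DS_yC_\Gamma\neq0$ exactly for the points $y$ lying in $\Gamma$.*

*Proof.* Let $A=(R\otimes k[\Gamma])^{G_0}$, with the odd derivation $\delta$. On invariants, $r(b)\otimes1=-1\otimes b$ for $b\in\mathfrak g_0$. So $\delta^2$ acts through the vector field $z\mapsto\pm[z^2,z]$ on $\Gamma$, which is zero. Thus $A$ is a bounded below complex of $G$-modules.

As a superalgebra, $A\cong\Lambda\mathfrak g_1^*\otimes k[\Gamma]$. Let $\mathfrak n$ be the nilpotent ideal generated by its odd elements. Filter $A$ by the subcomplexes $\bigoplus_i(\mathfrak n^{q-i}\cap A^i)$, where $\mathfrak n^j=A$ for $j\le0$. This filtration is finite in each degree.

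The induced differential on the associated graded is $k[\Gamma]$-linear. It sends an exterior generator to the corresponding linear function on $\Gamma$, up to sign. This is the Koszul complex computing $\operatorname{Tor}^S(k,k[\Gamma])$, which is finite-dimensional. Hence $A$ has finite-dimensional total cohomology, and $C_\Gamma=iA$ is compact.

Let $y\in V(K)$, where we may take $K$ algebraically closed. The operator $D_y=\delta+\ell(y)$ is a derivation of $A_K$. The maximal ideals of $A_K$ are the kernels of evaluation at $(e,z)$, for $z\in\Gamma(K)$. The value of $D_yf$ at $(e,z)$ is the derivative of $f(\cdot,z)$ at $e$ in the direction $z-y$.

If $y\in\Gamma(K)$, evaluation at $(e,y)$ kills all coboundaries. So the class of $1$ is nonzero.

If $y\notin\Gamma(K)$, we use the standard argument for a nowhere vanishing odd vector field (cf. [SS1]). The elements $D_y\theta$, for $\theta\in R^{G_0}$ odd, have no common zero. So $1=\sum a_iD_y\theta_i$ with each $a_i$ even. The element $\theta=\sum a_i\theta_i$ then satisfies $D_y\theta\in1+\mathfrak n_K$. This remains true after replacing $\theta$ by its $T_y$-invariant component. Now $u=D_y\theta$ is an invertible cocycle, and $D_y(\theta u^{-1})=1$. So the ring $DS_yA$ is zero. ∎

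**Proof of Theorem A(1).** Tensor (4.1) with $C$ and apply Lemma 3.1. This gives
$$\langle C\rangle=\langle C\otimes\kappa_x: x\text{ a point}\rangle=\langle\kappa_x: DS_xC\ne0\rangle .$$
So a localizing ideal consists of all objects supported in the union of the supports of its members. In particular, nonzero objects have nonempty support.

To see that every subset occurs, it suffices to show $\operatorname{supp}\kappa_x=\{x\}$. This support is nonempty. Suppose $DS_y\kappa_x\neq0$. Applying $DS_y$ to
$$C_\Gamma\otimes\kappa_x\cong DS_xC_\Gamma\otimes_K\kappa_x$$
shows that $y\in\Gamma$ if and only if $x\in\Gamma$, for every $\Gamma$. Hence $y\sim x$. ∎

## 6. Thick ideals and the topology

**Lemma 6.1.** *Compact objects have closed support.*

*Proof.* Let $M$ be a bounded complex of finite-dimensional modules. Let $Y$ be an irreducible component of the closure of $\{y\in V:DS_yM\neq0\}$. The operator $\partial+\xi$ has square zero on the finite free module $M^{T_Y}\otimes k[Y]$. The cohomology of its fibre at $y$ is $(DS_yM)^{T_Y}$.

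On a dense open subset of $Y$, no weight of $M$ that is nontrivial on $T_Y$ vanishes on $y^2$. There the fibre cohomology is all of $DS_yM$. So the fibre cohomology is nonzero on a dense subset of $Y$. By semicontinuity it is nonzero everywhere on $Y$. Hence $DS_yM\ne0$ for all $y\in Y$. ∎

The converse needs more than Proposition 5.1, as the example of $Q(2)$ shows. Call a subset $Z\subset X_G$ *orthogonal* if, for all $A,B\in\mathcal T$,
$$\operatorname{supp}B\subset Z\ \text{ and }\ \operatorname{supp}A\cap Z=\varnothing\quad\Longrightarrow\quad\operatorname{Hom}(B,A)=0 .$$

**Proposition 6.2.** *Closed subsets of $X_G$ are orthogonal.*

*Proof.* Let $Z$ be closed, and fix $B$ supported in $Z$. Let $Y\subset V$ be an irreducible closed cone. Let $\mathcal N$ be the class of graded $k[Y]$-modules $N$ such that
$$\operatorname{Hom}(B,A\otimes E_Y(N))=0\quad\text{for all $A$ supported outside $Z$.}$$
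This class has the two-out-of-three property. By Theorem 4.1, it suffices to prove $k[Y]\in\mathcal N$ for every $Y$.

The preimage of $Z$ in $Y$ is a closed cone. Let $J=(a_1,\dots,a_n)$ be its ideal, with each $a_i$ homogeneous.

If $N$ is $J$-power torsion, then $A\otimes E_Y(N)=0$ by Lemmas 3.1 and 3.2. So $N\in\mathcal N$.

Next let $a\in J$ be homogeneous, and put $E=E_Y(k[Y][a^{-1}])$. The same lemmas give $B\otimes E=0$. Since $E$ is a unital differential graded algebra, any map $B\to A\otimes E$ factors as
$$B\to B\otimes E\to A\otimes E\otimes E\to A\otimes E .$$
It is therefore zero, and $k[Y][a^{-1}]\in\mathcal N$.

Finally, consider the finite Čech complex
$$0\to k[Y]\to\bigoplus_ik[Y][a_i^{-1}]\to\bigoplus_{i<j}k[Y][(a_ia_j)^{-1}]\to\cdots .$$
Its cohomology modules are $J$-power torsion, so they lie in $\mathcal N$. So do all its terms after $k[Y]$. Applying two-out-of-three from right to left gives $k[Y]\in\mathcal N$. ∎

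**Proposition 6.3.** *An orthogonal subset is a union of supports of compact objects.*

*Proof.* Supports of compact objects are closed and stable under finite intersections, and $X_G$ is noetherian. So each $z\in X_G$ lies in a smallest such support $W_z$. If $y\in W_z$, then $\Gamma(y)\subset\Gamma(z)$ by Proposition 5.1. Since $G_0$ permutes the components of $\Gamma(z)$ transitively, we get
$$y\in W_z,\ y\ne z\quad\Longrightarrow\quad\dim\Gamma(y)<\dim\Gamma(z).\tag{6.1}$$

Let $Z$ be orthogonal and $x\in Z$. We show that $W_x\subset Z$. Suppose not, and choose $y\in W_x\setminus Z$ with $\dim\Gamma(y)$ maximal. Consider the thick ideals
$$\mathcal P=\{N\in\mathcal T^c:y\notin\operatorname{supp}N\},\qquad\mathcal I=\{N\in\mathcal T^c:\operatorname{supp}N\subset W_y\}.$$
By (F1) and the Künneth formula, $e_{\mathcal I}$ has support $W_y$ and $f_{\mathcal I}$ has the complementary support. Likewise, $f_{\mathcal P}$ has support $U=\{z:y\in W_z\}$. By (6.1), $U\cap W_y=\{y\}$.

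Take a compact $M$ with support $W_x$. Tensor $e_{\mathcal I}\to\mathbf 1\to f_{\mathcal I}$ with $M\otimes f_{\mathcal P}$ to obtain a triangle
$$A\to M\otimes f_{\mathcal P}\to B\to\Sigma A .$$
Here $\operatorname{supp}A=\{y\}$ and $\operatorname{supp}B=(W_x\cap U)\setminus\{y\}$. By (6.1) and the choice of $y$, the latter set lies in $Z$. Orthogonality now makes $B\to\Sigma A$ zero, so $B$ is a summand of $M\otimes f_{\mathcal P}$.

By (F1), $B\oplus\Sigma B\cong N\otimes f_{\mathcal P}$ for some compact $N$. Thus $\operatorname{supp}N\cap U=\operatorname{supp}B$. Both $x$ and $y$ lie in $U$, so $\operatorname{supp}N$ contains $x$ but not $y$. This contradicts $y\in W_x$. ∎

**Proof of Theorem A(2).** Let $Z$ be closed. By Propositions 6.2 and 6.3, each of its finitely many generic points lies in the support of a compact object supported in $Z$. By Lemma 6.1, the direct sum of these objects has support exactly $Z$. Hence every specialization-closed subset is the support of a thick tensor ideal.

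Conversely, let $\mathcal I$ be a thick tensor ideal, and let $M$ be a compact object supported in $\bigcup_{N\in\mathcal I}\operatorname{supp}N$. Then $M\in\langle\mathcal I\rangle$ by part (1), and so $M\in\mathcal I$ by (F1). This proves the bijection.

A support datum on a noetherian sober space that classifies the thick tensor ideals identifies that space with the Balmer spectrum [B, Theorem 5.2]. ∎

**Proof of Theorem A(3).** A smashing tensor ideal $\mathcal L$ has a triangle $e\to\mathbf 1\to f$ with $\mathcal L=\langle e\rangle$, $\mathcal L^\perp=\langle f\rangle$ and $e\otimes f=0$ [BF]. The supports of $e$ and $f$ are complementary. By part (1), $\operatorname{supp}e$ is therefore orthogonal. Proposition 6.3 and part (1) show that $\mathcal L$ is generated by compact objects. ∎

## 7. Quasireductive supergroups

Let $G$ be quasireductive, so that $\operatorname{Rep}G$ and $\operatorname{rep}G$ are Frobenius categories.

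**Proof of Corollary B.** Let $pk$ be a projective resolution of $k$, and let $\widehat k$ be the cone of $pk\to ik$. The functor $M\mapsto M\otimes\widehat k$ is the usual equivalence from the stable category of $\operatorname{Rep}G$ to the acyclic complexes in $\mathcal T$. These are exactly the objects supported in $X_G\setminus\{0\}$. So Theorem A(1) classifies the localizing ideals.

Let $x\neq0$. Since $R$ is a summand of $\kappa_0$, the functor $DS_x$ kills injective modules. It then kills $pk$, which is a union of bounded complexes of injectives. Hence $DS_x\widehat k=K$, and
$$\operatorname{supp}(M\otimes\widehat k)=\operatorname{supp}M\setminus\{0\}.$$
Theorem A(1) now gives the projectivity criterion. For finite-dimensional $M$, points over $k$ suffice by Lemma 6.1.

The stable category of $\operatorname{rep}G$ is the quotient of $D^b(\operatorname{rep}G)$ by the bounded complexes of projectives. These form the thick ideal with support $\{0\}$. So its spectrum is $X_G\setminus\{0\}$. ∎

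The variety $V$ can often be replaced by a much smaller one. A quasireductive subgroup $H\subset G$ is *splitting* if $k$ is a direct summand of $k[G/H]$ [SS2].

**Proposition 7.1.** *If $H$ is splitting in $G$, then $\pi:X_H\to X_G$ is a topological quotient map.*

*Proof.* Choose $T$ to contain a maximal torus of $H_0$, so that $\pi$ is defined and continuous. Restriction preserves injectives, and $\operatorname{supp}(C|_H)=\pi^{-1}(\operatorname{supp}C)$. Restriction is faithful on $\mathcal T$, because
$$\operatorname{Hom}_H(B,A)=\operatorname{Hom}_G(B,A\otimes k[G/H]).$$
In particular $\kappa_x|_H\neq0$, so $\pi$ is surjective.

Suppose $\pi^{-1}(Z)$ is closed. By Proposition 6.2 for $H$ and faithfulness, $Z$ is orthogonal. By Proposition 6.3, it is closed under specialization. So $Z$ is the union of the closures of the images of the finitely many generic points of $\pi^{-1}(Z)$. Hence $Z$ is closed. ∎

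For $GL(m|n)$ and $SOSp(m|2n)$, the defect subgroup is splitting [SS2, SV]. Its even part is a torus. Its odd part is $\bigoplus_i(\mathfrak g_{\alpha_i}\oplus\mathfrak g_{-\alpha_i})$, for a maximal set of linearly independent, mutually orthogonal isotropic roots. So $X_G$ is the quotient of this vector space by $\sim$. This gives the orthosymplectic analogue of the theorem of [BKN].

## 8. Tensor functors and their symmetries

A *tensor functor* here is a $k$-linear symmetric monoidal functor that is identified with extension of scalars on super vector spaces with trivial action. Morphisms of tensor functors respect this identification. So a construction on even vectors extends to odd vectors by applying it to $\Pi M$.

For a supercommutative algebra $B$, the group $\underline{\operatorname{Aut}}^\otimes(DS_x)(B)$ consists of the $B$-linear automorphisms of the tensor functor $DS_x(-)\otimes B$. By rigidity, every morphism of tensor functors on $\mathcal T^c$ is invertible.

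**Proof of Theorem C.** Let $\Phi:\mathcal T^c\to\mathrm{sVec}_L$ be a homological tensor functor, extended to $\mathcal T$ by (F2). The natural map $\Phi(C)\otimes\Phi(C')\to\Phi(C\otimes C')$ is an isomorphism on compact objects. Both sides are homological and preserve coproducts in each variable, so it is always an isomorphism.

For $x\in V(K)$, it follows that $\Phi(\kappa_x)$ is a supercommutative $K\otimes_kL$-algebra. Using Lemma 3.1, define
$$\Delta:DS_xM\to\Phi(M)\otimes_L\Phi(\kappa_x),\qquad\Delta(v)=\Phi(\phi_v)(1).$$
This map is $K$-linear and natural in $M$. It is monoidal, because $\phi_{v\otimes w}$ is the product of $\phi_v$ and $\phi_w$.

(1) The kernel of $\Phi$ is a proper localizing ideal. By (4.1), $\Phi(\kappa_x)\ne0$ for some $x$. Let $L'$ be the quotient of this algebra by a maximal ideal. Then $\Delta$ induces a morphism of tensor functors $DS_x\otimes_KL'\to\Phi\otimes_LL'$, which is invertible.

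(2) Take $K=L=k$ and $\Phi=DS_x$. Then $\mathcal A=DS_x\kappa_x$ is the algebra in the statement. Evaluation at $g=e$, $t=1$ kills coboundaries. It defines an algebra map $\varepsilon:\mathcal A\to k$ with $(1\otimes\varepsilon)\Delta=\mathrm{id}$.

Each algebra map $\psi:\mathcal A\to B$ gives a tensor automorphism $\beta_\psi=(1\otimes\psi)\Delta$. We show that $\psi\mapsto\beta_\psi$ is bijective.

By (F2), $\mathcal A$ is spanned by the images of the maps $DS_x(u)$, for $u:M\to\kappa_x$ with $M$ compact. Such a map $u$ is adjoint to some $\phi_w:\mathbf 1\to M^\vee\otimes\kappa_x$. So the image of $DS_x(u)$ is spanned by the coefficients of $\Delta(w)$. Hence $\beta_\psi$ determines $\psi$.

Conversely, let $\alpha$ be a tensor automorphism over $B$. The colimit formula in (F2) extends it to a monoidal automorphism on $\mathcal T$. Since $\kappa_x$ is an algebra in $\mathcal T$, the map $\alpha_{\kappa_x}$ is an algebra automorphism of $\mathcal A\otimes B$. Put $\psi=(\varepsilon\otimes1)\alpha_{\kappa_x}|_{\mathcal A}$. Naturality with respect to $\phi_v$ gives
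$$(\alpha_M\otimes\alpha_{\kappa_x})\Delta(v)=\Delta(v).$$
Applying $\varepsilon$ yields $\alpha_M(\beta_\psi(v))=v$. Thus $\alpha^{-1}=\beta_\psi$, which proves surjectivity.

(3) The semisimple element $x^2$ is conjugate to all its nonzero multiples, so $x^2=0$ and $T_x$ is trivial. The substitution $g=h\gamma(t)^{-1}$ turns $\ell(x)+t\,r(x)$ into $\ell(x)+r(x)$, the adjoint vector field of $x$. Hence
$$\mathcal A\cong k[\widetilde{G_x}][t^{\pm1}].$$
By the formula for $\phi_v$, the point $(h,t)$ acts by $\sum v_i\mapsto\gamma(t)^{-1}\sum t^{-i}v_i$, followed by the action of $h\in\widetilde{G_x}$. So the symmetry group is the product of its subgroups $\widetilde{G_x}$ and $\mathbb G_m$. The first is the kernel of the action on the line $DS_x(\Sigma\mathbf 1)$, so it is normal.

Finally, let $G$ be quasireductive. Its stable category is both an additive quotient of $\operatorname{rep}G$ and a Verdier quotient of $D^b(\operatorname{rep}G)$. A middle-exact tensor functor that kills projectives is a homological tensor functor on the stable category, so (1) applies to it. For $x\ne0$, the functor $DS_x$ factors through both quotients, and passing to either quotient does not change its natural automorphisms. ∎
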